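# Relative exact structures for families of modules: Auslander–Reiten components and virtual degenerations

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Crawley-Boevey, all but countably many Auslander–Reiten components of a tame algebra are homogeneous tubes. We prove a counterpart for arbitrary finite dimensional algebras over uncountable algebraically closed fields: all but countably many components are of the form $\mathbb ZA_\infty$ or are stable tubes. Over any algebraically closed field, we deduce that in each dimension only finitely many almost split sequences have more than two middle terms. The proof uses the exact structure in which the modules defined over a subfield are projective-injective. With a second relative exact structure, we answer Riedtmann's question on degenerations: over every wild algebra, the hom order does not imply virtual degeneration.

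## 1. Introduction

The shape of a component of the Auslander–Reiten quiver records how the almost split sequences in it fit together. An infinite component without projective and injective modules is either a stable tube, by Happel, Preiser and Ringel [HPR], or of the form $\mathbb Z\Delta$, by Zhang [Zh]. Crawley-Boevey and Ringel [CBR] showed that a large variety of quivers $\Delta$ occur. For a fixed algebra, however, one expects most components to be very simple. Ringel [Ri2] asked whether all but finitely many are stable tubes or of the form $\mathbb ZA_\infty$, $\mathbb ZA_\infty^\infty$ or $\mathbb ZD_\infty$.

**Definition 1.1.** A component is *quasi-serial* if it is isomorphic to $\mathbb ZA_\infty$ or to a stable tube $\mathbb ZA_\infty/\langle\tau^n\rangle$.

For tame algebras, Crawley-Boevey [CB1] proved that in each dimension almost all indecomposable modules lie in homogeneous tubes. For wild algebras, the shapes are known in special classes, such as hereditary algebras [Ri1] and blocks of group algebras [E]. Recently, Chang and Tang [CT] proved that a representation-infinite algebra over a perfect field has infinitely many components. To our knowledge, no general result restricts the shape of most components of a wild algebra. Our first result is the following.

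**Theorem 1.2** (see Theorem 5.1 and Corollary 5.2 for details). *Let $A$ be a finite dimensional algebra over an uncountable algebraically closed field. Then all but countably many components of the Auslander–Reiten quiver of $A$ are quasi-serial.*

Here "countably many" cannot be improved (Example 5.5). The theorem answers Ringel's question up to countably many components, and with a shorter list of shapes. It does not settle that question as posed: we do not know whether infinitely many of the remaining components can lie outside his list. In each dimension we do obtain finiteness, over any algebraically closed field.

**Theorem 1.3** (see Theorem 5.3 for details). *For each $d$, only finitely many indecomposable $A$-modules of dimension $d$ are end terms of almost split sequences with more than two indecomposable middle terms.*

Our method comes from the work of Liu, Yang and Zhou [LYZ] on hearts of twin cotorsion pairs; see also [AS]. Given a subcategory $\mathcal W$, they keep only the conflations which are both $\mathcal W$-monic and $\mathcal W$-epic. Then $\mathcal W$ becomes projective-injective, and the almost split sequences with end terms outside $\mathcal W$ survive. Moreover, the kernel-cokernel pairs of their ideal quotient come from the retained conflations.

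We take for $\mathcal W$ the modules defined over a subfield. No cotorsion pair is present, so their lifting theorem does not apply. Its place is taken by Theorem 3.5, which says that irreducible morphisms outside $\mathcal W$ are inflations or deflations of the relative structure. Generic modules [CB2] then provide a $\tau$-invariant additive function, which we use in the manner of Webb [W].

Relative exact structures also settle a problem on degenerations. Let $M,N$ have the same dimension vector, and put $[M,N]=\dim\operatorname{Hom}(M,N)$. One writes

- $M\le_{\deg}N$ if $N$ lies in the orbit closure of $M$;
- $M\le_{\rm vir}N$ if $M\oplus Z\le_{\deg}N\oplus Z$ for some $Z$;
- $M\le_{\hom}N$ if $[M,T]\le[N,T]$ for all $T$, or equivalently $[T,M]\le[T,N]$ for all $T$.

Each condition implies the next. Riedtmann [Rd2] proved that the last two are equivalent for representation-finite algebras. Bongartz [Bo1] proved that all three are equivalent for Euclidean quivers. Carlson's example in [Rd2] separates the first two. Whether $\le_{\hom}$ always implies $\le_{\rm vir}$ is a question going back to [Rd2]; see also [Bo2, Sm]. We answer it negatively.

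**Theorem 1.4** (see Theorem 6.3 for details). *Every wild algebra has modules with $M\le_{\hom}N$ and $M\not\le_{\rm vir}N$. If the ground field is not algebraic over a finite field, they can be chosen so that $M^t\not\le_{\rm vir}N^t$ for all $t\ge1$.*

Section 2 collects the results that we quote. Section 3 introduces the relative exact structure and treats irreducible morphisms. Section 4 constructs the additive function. Theorems 1.2 and 1.3 are proved in Section 5, and Theorem 1.4 in Section 6.

## 2. Preliminaries

Throughout, $k$ is an algebraically closed field and $A$ is a finite dimensional $k$-algebra with Auslander–Reiten quiver $\Gamma_A$. Modules are finite dimensional unless we say otherwise, and $\operatorname{Mod}A$ is the category of all $A$-modules. For a non-projective indecomposable $M$, let $\alpha(M)$ be the number of indecomposable summands of the middle term of the almost split sequence ending in $M$.

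**Lemma 2.1** [ARS, Chapters IV–VI].

1. *Let $0\to X\xrightarrow{f}Y\xrightarrow{\pi}C\to0$ be exact with $f$ irreducible. For every morphism $v:V\to C$, either $v$ factors through $\pi$, or $\pi$ factors through $v$.*
2. *(Harada–Sai) A composite of $2^d-1$ non-isomorphisms between indecomposable modules of dimension at most $d$ is zero.*
3. *(Auslander) A component whose modules have bounded dimension contains a projective module.*
4. *A short exact sequence stays exact under $\operatorname{Hom}(X,-)$ if and only if it stays exact under $\operatorname{Hom}(-,\tau X)$.*
5. *Let $M$ be indecomposable. A non-split exact sequence $0\to\tau M\to E\to M\to0$ is almost split if and only if every non-invertible endomorphism of $M$ factors through $E\to M$.*

A function on a component is *additive* if its values on each almost split sequence have alternating sum zero.

**Proposition 2.2** [Rd1, HPR]. *A component without projective and injective modules is isomorphic to $\mathbb ZT/\Pi$, where $T$ is a valued tree and $\Pi$ is an admissible group of automorphisms. If the component has a $\tau$-invariant additive function with positive integer values, then one of the following holds.*

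- (a) *$T=A_\infty$, and the component is quasi-serial.*
- (b) *$T$ is Euclidean.*
- (c) *$T$ is $A_\infty^\infty$, $B_\infty$, $C_\infty$ or $D_\infty$, and the function takes equal values at the two ends of some arrow.*

An object of $\operatorname{Mod}A$ is *endofinite* if it has finite length over its endomorphism ring.

**Proposition 2.3** [CB2]. *An endofinite module is a direct sum of copies of finitely many indecomposable endofinite modules. The endomorphism ring of each of these is local with nilpotent radical.*

Every $X\in\operatorname{Mod}A$ has a minimal projective presentation $P_1\to P_0$. Put $\tau X=\operatorname{Ker}(\nu P_1\to\nu P_0)$, where $\nu=\operatorname{Hom}_k(A,k)\otimes_A-$. This construction commutes with direct sums. Since $\nu$ is an equivalence between all projective and all injective modules, $\tau$ induces an equivalence $\underline{\operatorname{Mod}}A\to\overline{\operatorname{Mod}}A$, as it does for finite dimensional modules; see [K].

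For a field extension $K/k$, write $A_K=A\otimes_kK$ and $X_K=X\otimes_kK$.

**Lemma 2.4.** *Let $K$ be algebraically closed. The functor $X\mapsto X_K$ preserves minimal left and right almost split morphisms. It identifies $\Gamma_A$ with a union of components of $\Gamma_{A_K}$, which contains all projective and injective vertices.*

*Proof.* The functor preserves indecomposability, because $\operatorname{End}(X_K)=\operatorname{End}(X)\otimes_kK$. It preserves non-isomorphism by the Noether–Deuring theorem. It commutes with $\tau$, radicals and socles, and it preserves almost split sequences by Lemma 2.1(5). The assertions follow. ∎

We will also use the following form of linear compactness.

**Lemma 2.5.** *A directed inverse system of non-empty finite dimensional affine spaces over a field, with affine transition maps, has a non-empty limit.*

## 3. Irreducible morphisms are inflations or deflations

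In this section and the next, $K$ is an algebraically closed field of infinite transcendence degree over $k$, and $B=A_K$. Dimensions of $B$-modules are taken over $K$.

Call a $B$-module *constant* if it is isomorphic to some $X_K$, and let $\mathcal W$ be the subcategory of constant modules. By Lemma 2.4, it is closed under direct summands, $\tau$ and $\tau^{-1}$.

**Definition 3.1** (compare [LYZ, Definition 3.1]). A short exact sequence of $B$-modules is *$\mathcal W$-epic* if it stays exact under $\operatorname{Hom}_B(W,-)$ for all $W\in\mathcal W$. It is *$\mathcal W$-monic* if it stays exact under $\operatorname{Hom}_B(-,W)$ for all $W\in\mathcal W$. It is an *$\mathbb F$-sequence* if both conditions hold.

The $\mathbb F$-sequences form an exact structure in which the objects of $\mathcal W$ are projective-injective; compare [LYZ, Proposition 3.4]. In our situation this structure has a concrete description.

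**Lemma 3.2.** *For an exact sequence $0\to X\to Y\to Z\to0$ of $B$-modules, the following are equivalent:* (a) *it is $\mathcal W$-epic;* (b) *it is $\mathcal W$-monic;* (c) *it splits in $\operatorname{Mod}A$.*

*Proof.* Conditions (a) and (b) are equivalent by Lemma 2.1(4). Since $\operatorname{Hom}_B(V_K,-)=\operatorname{Hom}_A(V,-)$, condition (c) implies (a).

Assume (a). The $A$-module $Z$ is the directed union of its finite dimensional $A$-submodules $V$. The $A$-linear lifts to $Y$ of the inclusion $V\to Z$ form a non-empty affine subspace of the finite dimensional $K$-space $\operatorname{Hom}_A(V,Y)$. By Lemma 2.5 they can be chosen compatibly, which gives an $A$-linear section. ∎

The next observation corresponds to [LYZ, Proposition 5.7].

**Lemma 3.3.** *An almost split sequence ending in a non-constant module is an $\mathbb F$-sequence.*

*Proof.* No morphism from an object of $\mathcal W$ to the end term is a retraction. Hence the sequence is $\mathcal W$-epic, and Lemma 3.2 applies. ∎

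After choosing bases, $B$-modules and their morphisms are given by matrices over $K$. Applying $\sigma\in\operatorname{Aut}(K/k)$ to the entries gives an autoequivalence $M\mapsto M^\sigma$ which preserves dimensions. For $W=X_K$ we use a basis of $X$, so that $W^\sigma=W$.

Let $L\subset K$ be an algebraically closed subfield of finite transcendence degree over $k$. There is $\sigma\in\operatorname{Aut}(K/k)$ such that $L$ and $\sigma L$ are algebraically independent over $k$. They are then linearly disjoint, since $k$ is algebraically closed. We call such a $\sigma$ *generic for $L$*.

**Lemma 3.4.** *Let $\sigma$ be generic for $L$.*

1. *If $v,w$ are matrices over $L$ with $vw\ne0$, then $vw^\sigma\neq0$.*
2. *If $M$ is a non-constant module given by matrices over $L$, then $M^\sigma\not\cong M$.*

*Proof.* (1) Some element $\sum_jv_{ij}\otimes w_{jl}$ of $L\otimes_kL$ is non-zero, since its image under multiplication is non-zero. The map $a\otimes b\mapsto a\sigma(b)$ is injective.

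(2) Let $R\subset L$ be the $k$-algebra generated by the entries of the matrices, and let $S=\operatorname{Spec}R$. These matrices define a family of modules $M_s$ over $S$. The points $s$ of $S_L$ with $M_s\cong M$ form a constructible set.

By linear disjointness, the $K$-point $\sigma|_R$ lies over the generic point of $S_L$. So if $M^\sigma\cong M$, this constructible set contains a non-empty open subset. It then contains a point of $S(k)$, and $M$ is constant, a contradiction. ∎

Now we can prove the main result of this section.

**Theorem 3.5.** *Let $f:M\to N$ be an irreducible morphism between non-constant indecomposable $B$-modules. Then $f$ is the monomorphism or the epimorphism of an $\mathbb F$-sequence.*

*Proof.* The morphism $f$ is injective or surjective. The duality $\operatorname{Hom}_K(-,K)$ preserves constant modules and $\mathbb F$-sequences, so we may assume that $f$ is injective. Let $\pi:N\to C$ be its cokernel, which is non-zero.

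It suffices to show that $\pi$ does not factor through an object of $\mathcal W$. Indeed, by Lemma 2.1(1), every morphism from an object of $\mathcal W$ to $C$ then factors through $\pi$, and Lemma 3.2 applies.

Suppose that $\pi$ factors through a morphism $v:W\to C$ with $W\in\mathcal W$. Let $d=\dim N$. By an *$n$-chain* we mean a composite of $n$ non-isomorphisms between indecomposable modules of dimension $d$; identities are $0$-chains. By Lemma 2.1(2) we can make two maximal choices.

- Choose a factorization $\pi=vuc$, where $c:N\to X$ is an $n$-chain and $u:X\to W$, with $n$ maximal.
- Choose an $m$-chain $h:Y\to N$ with $\pi h\ne0$, with $m$ maximal.

All these modules and morphisms, including the terms of the two chains, are given by matrices over some $L$ as above. Let $\sigma$ be generic for $L$, and consider
$$\varphi=v\,(uc)^\sigma:N^\sigma\longrightarrow C .$$
By Lemma 3.4(2), $N^\sigma\not\cong N$. So every morphism between these two modules is a $1$-chain. Lemma 2.1(1) leaves two cases.

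*Case 1: $\pi=\varphi g$ for some $g:N\to N^\sigma$.* Then $\pi=v\,u^\sigma(c^\sigma g)$, and $c^\sigma g$ is an $(n+1)$-chain. This contradicts the choice of $n$.

*Case 2: $\varphi=\pi g$ for some $g:N^\sigma\to N$.* Then $\pi\,(gh^\sigma)=v\,(uch)^\sigma$. This is non-zero by Lemma 3.4(1), because $v(uch)=\pi h\neq 0$. But $gh^\sigma$ is an $(m+1)$-chain, which contradicts the choice of $m$. ∎

## 4. An additive function

Let $G\in\operatorname{Mod}A$ have a local endomorphism ring. For $X\in\operatorname{Mod}A$, the morphisms $G\to X$ which are not sections form a subgroup of $\operatorname{Hom}_A(G,X)$. Denote the quotient by $S_G(X)$.

Then $S_G$ is an additive functor, and $S_G(X)\ne0$ if and only if $G$ is a direct summand of $X$. If $M$ is a $B$-module, then $K$ acts on $M$ by $A$-linear maps, so $S_G(M)$ is a $K$-vector space.

**Definition 4.1.** For a $B$-module $M$, put
$$\ell(M)=\sum_G\dim_KS_G(M),$$
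where $G$ runs over the isomorphism classes in $\operatorname{Mod}A$ with local endomorphism ring.

**Lemma 4.2.** *The number $\ell(M)$ is finite, and it is positive if $M\neq0$. For every $\mathbb F$-sequence $0\to X\to Y\to Z\to0$ we have $\ell(Y)=\ell(X)+\ell(Z)$.*

*Proof.* As an $A$-module, $M$ is endofinite. By Proposition 2.3 and Azumaya's theorem, only finitely many $G$ contribute, and at least one does if $M\ne0$.

Fix $0\neq g\in G$. Evaluation at $g$ is a $K$-linear map $\operatorname{Hom}_A(G,M)\to M$ whose kernel contains no section. Hence $\dim_KS_G(M)\le\dim_KM$.

An $\mathbb F$-sequence splits in $\operatorname{Mod}A$ by Lemma 3.2. So each $S_G$ sends it to a short exact sequence of $K$-spaces. ∎

**Lemma 4.3.** *A non-constant indecomposable $B$-module $M$ has no non-zero finite dimensional direct summand in $\operatorname{Mod}A$.*

*Proof.* Let $i:G\to M$ be a section in $\operatorname{Mod}A$, with $G$ finite dimensional and indecomposable. Let $g:G\to E$ be minimal left almost split.

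The $B$-linear extension $G_K\to M$ of $i$ is not a section, since $M$ is indecomposable and non-constant. By Lemma 2.4 it factors through $g_K$. Hence $i$ factors through $g$. So $g$ is a section, a contradiction. ∎

**Proposition 4.4.** *If $M$ is a non-constant indecomposable $B$-module, then $\ell(\tau M)=\ell(M)$.*

*Proof.* A minimal projective presentation of $M$ over $B$ is also one over $A$, since $\operatorname{rad}B=(\operatorname{rad}A)B$. The Nakayama functors of $A$ and $B$ agree on it. Hence $\tau M$ can be computed over either algebra, and $\tau$ sends multiplication by $c\in K$ on $M$ to multiplication by $c$ on $\tau M$.

Write $M\cong\bigoplus_{i=1}^rG_i^{(I_i)}$ in $\operatorname{Mod}A$, with pairwise non-isomorphic indecomposable $G_i$. Then
$$\tau M\cong\bigoplus_{i=1}^r(\tau G_i)^{(I_i)}.$$
Both $M$ and $\tau M$ are non-constant. By Lemma 4.3, neither has a non-zero projective or injective summand in $\operatorname{Mod}A$.

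The ring $\overline{\operatorname{End}}(\tau G_i)\cong\underline{\operatorname{End}}(G_i)$ is local, so $\tau G_i$ is indecomposable. It is endofinite, being a summand of $\tau M$, and so its endomorphism ring is local.

Endomorphisms of $G_i$ factoring through a projective module are non-invertible. So a morphism starting in $G_i$ is a section if and only if it is one in $\underline{\operatorname{Mod}}A$. The analogous statement holds for $\tau G_i$ and $\overline{\operatorname{Mod}}A$. The equivalence $\tau$ therefore shows that the $\tau G_i$ are pairwise non-isomorphic, and it gives $K$-linear isomorphisms $S_{G_i}(M)\cong S_{\tau G_i}(\tau M)$. ∎

## 5. Almost split sequences

We now combine the results of the last two sections.

**Theorem 5.1.** *Let $K/k$ be any extension of algebraically closed fields. Every component of $\Gamma_{A_K}$ either consists of constant modules or is quasi-serial.*

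*Proof.* By Lemma 2.4 we may enlarge $K$, so we assume that it has infinite transcendence degree over $k$. Let $\mathcal C$ be a component containing a non-constant module. By Lemma 2.4, all its modules are non-constant, and none is projective or injective.

By Lemmas 3.3 and 4.2, $\ell$ is a positive additive function on $\mathcal C$. It is $\tau$-invariant by Proposition 4.4. We exclude cases (b) and (c) of Proposition 2.2.

Let $M\to N$ be an arrow of $\mathcal C$. By Theorem 3.5 and Lemma 4.2, $\ell(M)$ and $\ell(N)$ differ by the value of $\ell$ on a non-zero kernel or cokernel. Hence $\ell(M)\ne\ell(N)$, which excludes (c).

Suppose that $T$ is Euclidean. The dimension is a positive additive function on $\mathbb ZT$. Its values on consecutive slices are the vectors $c^nv$ for $n\in\mathbb Z$, where $c$ is a Coxeter transformation and $v$ is the vector of values on one slice.

There is $h\geq1$ such that $c^hv-v$ is fixed by $c$ [DR]. Thus $c^{nh}v=v+n(c^hv-v)$ for all $n\in\mathbb Z$, and positivity forces $c^hv=v$. So the dimensions in $\mathcal C$ are bounded, contrary to Lemma 2.1(3). This excludes (b). ∎

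**Corollary 5.2.** *If $k$ is uncountable, then all but countably many components of $\Gamma_A$ are quasi-serial.*

*Proof.* Write $A=A_0\otimes_{k_0}k$, where $k_0\subset k$ is a countable algebraically closed subfield containing the structure constants of $A$. There are only countably many isomorphism classes of $A_0$-modules. Apply Theorem 5.1 to the extension $k/k_0$. ∎

The next result holds for every algebraically closed field $k$.

**Theorem 5.3.** *For each $d$, all but finitely many indecomposable $A$-modules $M$ of dimension $d$ admit a chain of irreducible monomorphisms*
$$M_1\to M_2\to\dots\to M_n=M$$
*between non-projective indecomposable modules, with $\alpha(M_1)=1$ and $\alpha(M_i)=2$ for $i\geq2$. In particular, $\alpha(M)\le2$ for all but finitely many such $M$.*

*Proof.* In a quasi-serial component, the ray from the boundary to $M$ is such a chain.

The existence of such a chain is a first order condition on the matrices defining $M$, with the structure constants of $A$ as parameters. Indeed, $n\le d$, and all modules involved have dimension bounded in terms of $d$ and $\dim A$. Almost split sequences are recognized by Lemma 2.1(5). An irreducible monomorphism $M_i\to M_{i+1}$ exists exactly when $\dim M_i<\dim M_{i+1}$ and $M_i$ is a summand of the middle term of the almost split sequence ending in $M_{i+1}$.

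Suppose that there are pairwise non-isomorphic indecomposables $M^{(1)},M^{(2)},\dots$ of dimension $d$ without such a chain. Let $K$ be a non-principal ultrapower of $k$ indexed by $\mathbb N$, and let $M$ be the ultraproduct of the $M^{(j)}$.

By Łoś's theorem, $M$ is an indecomposable $A_K$-module without such a chain. It is not constant, since $M\cong X_K$ would give $M^{(j)}\cong X$ for infinitely many $j$. This contradicts Theorem 5.1. ∎

**Corollary 5.4.** *Let a connected algebraic group $H$ act on $A$ by algebra automorphisms. If $M$ lies in a component which is not quasi-serial, then the twisted module ${}^hM$ is isomorphic to $M$ for all $h\in H$.*

*Proof.* Let $K=\overline{k(H)}$, and let $\eta\in H(K)$ be the generic point. The component of ${}^\eta(M_K)$ is isomorphic to that of $M$. So ${}^\eta(M_K)\cong X_K$ for some $X$, by Theorem 5.1. Hence ${}^hM\cong X$ for all $h$ in a dense open subset $U$. Since $H=U^{-1}U$, the result follows. ∎

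**Example 5.5.** The string algebra $k[x,y]/(xy,x^3,y^3)$ has infinitely many components $\mathbb ZA_\infty^\infty$, all consisting of string modules [BR]. So Corollary 5.2 fails with "finitely many" in place of "countably many".

## 6. Virtual degenerations

We now make the members of a one-parameter family relatively injective. Let $U=\operatorname{Spec}D$ be a smooth irreducible affine curve. Let $\mathcal X$ be an $A$-$D$-bimodule which is finitely generated and projective over $D$. Let $\mathcal V$ be the class of modules $\mathcal X\otimes_DE$, where $E$ is a $D$-module of finite length.

For an $A$-module $M$, the $D$-module $\operatorname{Hom}_A(M,\mathcal X)$ is finitely generated and torsion-free, hence projective. Put
$$c(M)=\det\operatorname{Hom}_A(M,\mathcal X)\in\operatorname{Pic}U .$$

**Lemma 6.1.**

1. *The function $c$ is additive on $\mathcal V$-monic short exact sequences.*
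2. *If $M\le_{\rm vir}N$ and $[M,V]=[N,V]$ for all $V\in\mathcal V$, then $c(M)=c(N)$.*

*Proof.* (1) For a maximal ideal $\mathfrak m$ of $D$ we have
$$\operatorname{Hom}_A(-,\mathcal X)\otimes_D\widehat D_{\mathfrak m}\cong\varprojlim_n\operatorname{Hom}_A(-,\mathcal X/\mathcal X\mathfrak m^n).$$
Inverse limits are exact on systems of finite dimensional spaces. So $\operatorname{Hom}_A(-,\mathcal X)$ sends a $\mathcal V$-monic sequence to a short exact sequence of projective $D$-modules. Now take determinants.

(2) By Zwara's theorem [Zw], a degeneration $M\oplus Z\le_{\deg}N\oplus Z$ gives an exact sequence
$$0\to N\oplus Z\to M\oplus Z\oplus Z'\to Z'\to0 .$$
Counting dimensions shows that it is $\mathcal V$-monic. Apply (1). ∎

Let $\Lambda$ be the path algebra of the Kronecker quiver with three arrows. Let $Y\subset\mathbb P^2$ be a smooth cubic curve. As in [AK], a quasi-coherent sheaf $\mathcal F$ on $Y$ gives a $\Lambda$-module
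$$\Phi\mathcal F=\big(H^0(\mathcal F)\Rrightarrow H^0(\mathcal F(1))\big),$$
where the arrows act by the three coordinates. The functor $\Phi$ has a left adjoint, which sends $T=(T_0\Rrightarrow T_1)$ to
$$T^\sharp=\operatorname{Coker}\big(T_0^3\otimes\mathcal O_Y(-1)\to (T_0\otimes\mathcal O_Y)\oplus (T_1\otimes\mathcal O_Y(-1))\big).$$
If $\mathcal F$ is a skyscraper sheaf $\mathcal O_p$ or a line bundle of degree at least $4$, then $\mathcal F$ is $0$-regular on $\mathbb P^2$. It therefore has a linear presentation, and $(\Phi\mathcal F)^\sharp\cong\mathcal F$.

Fix a point $p\in Y$, a line bundle $L$ of degree $4$, and a line bundle $J$ of degree $3$. Put
$$M=\Phi(L\otimes J),\qquad N=\Phi L\oplus(\Phi\mathcal O_p)^3 .$$
Both modules have dimension vector $(7,10)$.

Let $j:U=\operatorname{Spec}D\to Y$ be an affine open subset not containing $p$, and let $\mathcal X=\Phi(j_*\mathcal O_U)$. By adjunction, for every $D$-module $E$,
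$$\operatorname{Hom}_\Lambda(M,\mathcal X\otimes E)\cong(L\otimes J)^{-1}(U)\otimes E,\qquad \operatorname{Hom}_\Lambda(N,\mathcal X\otimes E)\cong L^{-1}(U)\otimes E. \tag{6.1}$$

**Proposition 6.2.** *We have $M\le_{\hom}N$. For $t\geq1$ the following are equivalent:*

(a) $M^t\le_{\deg}N^t$;  (b) $M^t\le_{\rm vir}N^t$;  (c) $J^{\otimes t}\cong\mathcal O_Y(3tp)$.

*Proof.* Let $T$ be a $\Lambda$-module. Write $T^\sharp$ as the direct sum of a torsion sheaf and a vector bundle $\mathcal E$ of rank $r$. A non-zero section of $J$ embeds $L$ in $L\otimes J$ with cokernel of length $3$. Hence
$$[T,M]=[\mathcal E,L\otimes J]\le[\mathcal E,L]+3r\le[T,N].$$
So $M\le_{\hom}N$.

Clearly (a) implies (b). Assume (b), and take $U=Y\setminus\{p\}$. By (6.1) and Lemma 6.1, $J^{\otimes t}$ is trivial on $U$. This gives (c).

Assume (c). The bundle $J$ embeds $Y$ as a plane cubic, which is projectively normal. So the section of $J^{\otimes t}$ with divisor $3tp$ is the restriction of a ternary form of degree $t$. Every ternary form of degree $t$ is the determinant of a $t\times t$ matrix of linear forms [Di, Be]. This matrix gives an exact sequence
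$$0\to L^{\oplus t}\to(L\otimes J)^{\oplus t}\to \mathcal Q\to0,$$
where $\mathcal Q$ has length $3t$ and is supported at $p$.

The sequence stays exact under $\Phi$, since $H^1(L)=H^1(L(1))=0$. Moreover, $\Phi\mathcal Q$ is an iterated extension of $3t$ copies of $\Phi\mathcal O_p$. The middle term of a short exact sequence degenerates to the direct sum of its end terms, so (a) follows. ∎

In particular, if $J(-3p)$ has finite order $t>1$, then $M^t\le_{\deg}N^t$ although $M\not\le_{\rm vir}N$.

We call $A$ *wild* if there is an $A$-$k\langle x,y\rangle$-bimodule $Z$, free of finite rank over $k\langle x,y\rangle$, such that $Z\otimes-:\operatorname{Mod}k\langle x,y\rangle\to\operatorname{Mod}A$ preserves indecomposability and non-isomorphism. By Drozd's theorem, in the form proved in [BSZ], every algebra which is not tame is wild.

**Theorem 6.3.** *Let $A$ be wild. There are $A$-modules with $M'\le_{\hom}N'$ and $M'\not\le_{\rm vir}N'$. If $k$ is not algebraic over a finite field, they can be chosen so that $M'^{\,t}\not\le_{\rm vir}N'^{\,t}$ for all $t\ge1$.*

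*Proof.* Let $x,y$ be affine coordinates on a standard chart of $Y$, and let $F=k(Y)$. Then $F$ is an indecomposable $k\langle x,y\rangle$-module. So $G=Z\otimes F$ is an indecomposable $A$-module, and it is finite dimensional over $F$. For an open subset $U=\operatorname{Spec}D$ of the chart, put $\mathcal Y=Z\otimes D$.

*Step 1: a functor to $\Lambda$-modules.* By Proposition 2.3, the ring $R=\operatorname{End}_A(G)$ is local. Let $S\subset G$ be a simple $R$-submodule.

The division ring $R/\operatorname{rad}R$ is finite dimensional over its subfield $F$, since $S$ is. So it satisfies a polynomial identity, and it is finite dimensional over its centre by Kaplansky's theorem. The centre has transcendence degree at most one over $k$. By Tsen's theorem, $R/\operatorname{rad}R$ is commutative.

Fix $0\ne s\in S$ and put $w=(xs,ys,s)\in G^3$. By commutativity,
$$Rw=\{(xs',ys',s')\mid s'\in S\}.$$
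For a finite dimensional $A$-submodule $Q\subset G$ containing the entries of $w$, consider the $F$-subspace $\{\phi(w)\mid\phi\in\operatorname{Hom}_A(Q,G)\}$ of $G^3$. These subspaces decrease as $Q$ grows. Choose $Q$ for which the subspace is smallest. By Lemma 2.5, it then equals $Rw$.

For $T\in\operatorname{Mod}A$, define the $\Lambda$-module
$$\Theta T=\big(\operatorname{Hom}_A(Q,T)\Rrightarrow T\big),$$
where the arrows are evaluation at the three entries of $w$. The functor $\Theta$ has a left adjoint $\Psi$, which preserves finite dimensional modules. By the choice of $Q$, there is an $F$-linear isomorphism
$$\Theta G\cong(\mathcal X\otimes F)^m\oplus(F\Rrightarrow0)^a\oplus(0\Rrightarrow F)^b,\qquad m=\dim_FS\geq1.$$

*Step 2: the choice of $U$.* For a fixed $A$-module $T$, the module $\operatorname{Hom}_A(T,\mathcal Y)$ is the kernel of a map between finitely generated free $D$-modules. After shrinking $U$, this kernel commutes with $-\otimes_DE$ for all $E$. So we can choose $U$, with $p\notin U$, such that the following hold for all $D$-modules $E$.

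- (i) $\Theta(\mathcal Y\otimes E)\cong(\mathcal X\otimes E)^m\oplus(E\Rrightarrow0)^a\oplus(0\Rrightarrow E)^b$, as a $\Lambda$-$D$-bimodule.
- (ii) $\operatorname{Hom}_A(I/\operatorname{soc}I,\mathcal Y\otimes E)=\operatorname{Hom}_A(I,\mathcal Y\otimes E)$ for each indecomposable injective $I$.

For (ii), note that the equality holds for $E=F$, because $G$ has no injective summand. The set $U$ and the number $m$ do not depend on $J$.

*Step 3: the modules.* Let $M,N$ be as in Proposition 6.2. For every $A$-module $T$,
$$e(T):=[\Psi N,T]-[\Psi M,T]=[N,\Theta T]-[M,\Theta T]\ge0 .$$
Let $I$ run over the indecomposable injective $A$-modules, and put
$$M'=\Psi M\oplus\bigoplus_II^{e(I)},\qquad N'=\Psi N\oplus\bigoplus_I(I/\operatorname{soc}I)^{e(I)} .$$
The morphism $I\to I/\operatorname{soc}I$ is left almost split. So $[I,T]-[I/\operatorname{soc}I,T]$ is the multiplicity of $I$ in $T$.

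Hence, for indecomposable $T$, the number $[N',T]-[M',T]$ is $0$ if $T$ is injective and is $e(T)$ otherwise. Thus $M'$ and $N'$ have the same dimension vector, and $M'\le_{\hom}N'$.

*Step 4: the obstruction.* Both $M$ and $N$ are generated by their $7$-dimensional spaces at the source of the quiver. So each has Hom-space $E^7$ into $(E\Rrightarrow0)$ and Hom-space $0$ into $(0\Rrightarrow E)$.

By (i), (ii) and (6.1), we obtain $[M',\mathcal Y\otimes E]=[N',\mathcal Y\otimes E]$ for all $E$ of finite length. For the family $\mathcal Y$ we also obtain
$$c(N')-c(M')=m\,[J|_U]\in\operatorname{Pic}U .$$
By Lemma 6.1, $M'^{\,t}\le_{\rm vir}N'^{\,t}$ implies $tm\,[J|_U]=0$.

The group $\operatorname{Pic}U$ is the quotient of $\operatorname{Pic}Y$ by a finitely generated subgroup containing the class of $p$. The class of $J(-3p)$ can be any element of $\operatorname{Pic}^0Y$. This group is divisible and non-zero, hence not finitely generated. So we can choose $J$ with $m[J|_U]\neq0$, which proves the first assertion.

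If $k$ is not algebraic over a finite field, then $\operatorname{Pic}^0Y$ has infinite rank [FJ]. We can then choose $J$ such that $[J|_U]$ has infinite order. ∎

Together with [Rd2] and [Bo1], this gives the following.

**Corollary 6.4.** *For a connected acyclic quiver, the orders $\le_{\hom}$ and $\le_{\rm vir}$ coincide if and only if the quiver is Dynkin or Euclidean.*
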